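# The tricritical point of random (2+p)-SAT is not 2/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random 2-SAT formula of any density below its threshold stays satisfiable when 2n/3 random 3-clauses are added. The constant 2/3 was conjectured to be optimal, which would place the tricritical point of random (2+p)-SAT at 2/5. We disprove this conjecture. We also lower the best upper bound on the constant from 1.001 to Γ(2/3)²/Γ(1/3) = 0.68446…. Hence the tricritical point lies strictly between 0.4 and 0.40635.

## 1. Introduction

Let $F_n(c,\Delta)$ consist of $\lfloor cn\rfloor$ 2-clauses and $\lfloor\Delta n\rfloor$ 3-clauses on $n$ variables. The clauses are independent, and each is uniform among the clauses on distinct variables. We write "whp" for "with probability $1-o(1)$". The 2-clauses alone are satisfiable whp if $c<1$ and unsatisfiable whp if $c>1$ [8, 12]. Define

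$$\Delta_c=\sup\{\Delta:\ F_n(c,\Delta)\text{ is satisfiable whp for every }c<1\},\qquad p_c=\frac{\Delta_c}{1+\Delta_c}.$$

In the (2+p)-SAT model of Monasson, Zecchina, Kirkpatrick, Selman and Troyansky [15], a fraction $p$ of the clauses have length 3. The *tricritical point* $p_c$ is where the threshold stops being $1/(1-p)$, the value dictated by the 2-clauses alone.

### Previous results

- Achlioptas, Kirousis, Kranakis and Krizanc [2] proved $2/3\le\Delta_c\le2.28$. Their lower bound, $p_c\ge2/5$, has remained the best known.
- Achlioptas and Menchaca-Mendez [3, 4] proved $\Delta_c\le1.001$, so $p_c<0.501$. To my knowledge this is the best previous upper bound.
- It was conjectured that $\Delta_c=2/3$ (see [1, 3]). A variational replica calculation by Biroli, Monasson and Weigt [5] also gave $p_c=2/5$.
- An earlier non-rigorous analysis by Monasson and Zecchina [14] gave the range $[0.4,0.416]$ and a numerical estimate near $0.41$. They asked how the unit clause algorithm should be modified if $p_c>2/5$.

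The recent proofs that the $k$-SAT threshold exists [6] and has a variational description [17] concern formulas with a single clause length and do not locate $p_c$.

### New results

Put $\Delta^*=\Gamma(2/3)^2/\Gamma(1/3)=0.68446\ldots$

**Theorem 1.**

(a) There is an absolute constant $\delta>0$ such that, for every $c<1$, $F_n(c,\tfrac23+\delta)$ is satisfiable whp.

(b) For every $\Delta>\Delta^*$ there are $c<1$ and $\eta>0$ such that whp every assignment violates at least $\eta n$ clauses of $F_n(c,\Delta)$.

Consequently $2/3<\Delta_c\le\Delta^*$ and $2/5<p_c<0.40635$.

Part (a) refutes the conjecture. Its constant $\delta$ is small and we do not compute it. The exact value of $\Delta_c$ remains open.

Part (b) also shows that the standard backtracking algorithm ORDERED-DLL takes exponential time, with probability bounded away from zero, on random 3-SAT of density at least $2.6672$ (Section 7). The previous bound was $2.78$ [4]. Below $8/3=2.6666\ldots$ the algorithm succeeds without backtracking with probability bounded away from zero [7].

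### Method

We start from the idea of Istrate's analysis of random $k$-Horn formulas [13], which has antecedents in [7, 11]. Unit propagation is a time-dependent queue. Its Poisson arrivals are fed by the longer clauses, and the unrevealed part of the formula stays random. Applied directly to $F_n(c,\Delta)$, this gives exactly $2/3$.

We apply it to a different formula. We first show that replacing the 2-clauses by half as many equations between literals can only hurt, up to a negligible error. Contracting the equations leaves a 3-SAT formula whose variables have widely varying weights. Its queue has many types of customers, and the order of service now matters.

We serve some very heavy variables slightly early, so that we may choose their values. For a variable $R$ times heavier than those typically being forced, early service costs $O(1)$ and the choice gains order $\sqrt R$. Doing this at every scale lowers the load of the queue by a factor that does not depend on $c$.

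Part (b) uses the interpolation method [10, 18] at zero temperature, as in [3]. The new ingredient is a trial distribution with tail $x^{-1/3}$ spread over many scales.

## 2. Reduction to weighted 3-SAT

Write $\operatorname{viol}(F)$ for the minimum number of clauses of $F$ violated by an assignment. Let $P_n(c,\Delta)$ have $\mathrm{Po}(cn)$ 2-clauses and $\mathrm{Po}(\Delta n)$ 3-clauses, with all literals independent and uniform. In expectation only $O(1)$ of its clauses repeat a variable.

We use the standard differentiation formula for Poisson processes. If $\Pi_t$ has finite intensity $(1-t)\lambda_0+t\lambda_1$, and adding a point changes $\Phi$ by a bounded amount, then

$$\frac{d}{dt}\mathbb E\,\Phi(\Pi_t)=\int\mathbb E\big[\Phi(\Pi_t+x)-\Phi(\Pi_t)\big]\,(\lambda_1-\lambda_0)(dx).\tag{1}$$

Let $w=(w_i)_{i\in V}$ be positive integers with sum $n$, and write $w(A)=\sum_{i\in A}w_i$. A *$w$-random literal* picks variable $i$ with probability $w_i/n$ and a uniform sign. The formula $W(w,\Delta)$ has $\mathrm{Po}(\Delta n)$ clauses, each made of three independent $w$-random literals.

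Let $n_k$ be the number of variables of weight $k$. For $c<1$ put

$$v_k=\frac{(ck)^{k-1}e^{-ck}}{k!}\qquad(k\ge1).$$

This is the law of the total size of a $\mathrm{Po}(c)$ branching process, so $\sum_kv_k=1$. A sequence of weight vectors is *$c$-admissible* if $\sum_iw_i^2=O(n)$ and $kn_k/n\to v_k$ for each $k$.

**Proposition 2.** There is an absolute constant $\Delta_0\in(2/3,4/3]$ such that $\mathbb E\operatorname{viol}(W(w,\Delta_0))=o(n)$ for every $c\in[1/2,1)$ and every $c$-admissible sequence.

**Lemma 3.** Suppose that $\sum_iw_i^2=O(n)$, that $\Delta<\Delta_0\le2$, and that $\mathbb E\operatorname{viol}(W(w,\Delta_0))=o(n)$. Then $W(w,\Delta)$ is satisfiable whp.

Proposition 2 is proved in Sections 3 and 4, and Lemma 3 in Section 5. The next lemma links them to the mixed formula.

**Lemma 4.** Let $c<c'<1$, and let $w$ list the component sizes of the random graph $G(n,1-e^{-c'/n})$. Then

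$$\mathbb P\big(P_n(c,\Delta)\text{ is satisfiable}\big)\ge\mathbb P\big(W(w,\Delta)\text{ is satisfiable}\big)-o(1).$$

*Proof.* Process independent uniform pairs of literals $(\ell,\ell')$ in order, maintaining a forest on the variables. If the two variables lie in different trees, join them and impose the equation $\ell=\ell'$. Otherwise skip the pair.

Let $u(\alpha,\beta)$ be the probability that the equations from $\mathrm{Po}(\alpha)$ pairs, together with $\mathrm{Po}(\beta)$ 2-clauses and $\mathrm{Po}(\Delta n)$ 3-clauses, are satisfiable. Then $u(0,cn)$ is the left side of the lemma.

For $\alpha=c'n/2$, the trees span the components of $G(n,1-e^{-c'/n})$. Each tree has exactly two consistent assignments, so it acts as one variable, and a uniform literal becomes a $w$-random literal. Thus $u(c'n/2,0)$ is the probability on the right side.

For a satisfiable system, let $q$ be the fraction of the $2n$ literals that are false in every solution. For an unsatisfiable system put $q=0$. Let $w_{\max}$ be the size of the largest tree.

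A new 2-clause destroys satisfiability with probability exactly $q^2$. A new pair destroys it whenever one literal is always false, the other is always true, and they lie in different trees. This has probability at least $2q^2-qw_{\max}/n$. Differentiating the Poisson probabilities gives

$$\frac d{dt}\,u\Big(\frac{(1-t)c'n}2,\ tcn\Big)\ \ge\ \mathbb E\Big[(c'-c)nq^2-\frac{qw_{\max}}2\Big]\ \ge\ -\frac{\mathbb E\,w_{\max}^2}{16(c'-c)n}.$$

The component of a given vertex is dominated by a subcritical branching process, so $\mathbb E\sum_iw_i^3=O(n)$. Hence $\mathbb E\,w_{\max}^2=O(n^{2/3})$, uniformly in $t$. Integrate over $t\in[0,1]$. ∎

**Proof of Theorem 1(a).** Fix $\Delta<\Delta_0$ and $c<c'<1$ with $c'\ge1/2$. The random weights in Lemma 4 satisfy $\mathbb E\sum w_i^2=O(n)$, and $kn_k/n\to v_k$ in probability [9], with $v_k$ taken at $c'$.

So for any $\eta>0$ there are $C$ and $\eta_n\to0$ such that, for large $n$, with probability at least $1-\eta$,

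$$\sum_i w_i^2\le Cn\quad\text{and}\quad|kn_k/n-v_k|\le\eta_n\ \text{ for all }k\le1/\eta_n.$$

For each $n$, take the vector with these properties for which $W(w,\Delta)$ is least likely to be satisfiable. These vectors form a $c'$-admissible sequence, so Proposition 2 and Lemma 3 apply to them. Since $\eta$ is arbitrary, Lemma 4 shows that $P_n(c,\Delta)$ is satisfiable whp.

This holds for all $c<1$ and $\Delta<\Delta_0$. Finally, $F_n(c,\Delta)$ can be coupled to be whp a subformula of a Poisson formula with slightly larger densities. So any $\delta\in(0,\Delta_0-2/3)$ works. ∎

## 3. A service schedule with smaller load

Throughout this section $c\in[1/2,1)$ and $\varepsilon=1-c$. We have

$$v_k=c^{-1}e^{-\lambda k}\,\frac{k^{k-1}e^{-k}}{k!},\qquad\lambda=c-1-\ln c\in[0,\varepsilon^2].$$

Stirling's formula therefore gives

$$v_k\le k^{-3/2}\ \text{ for all }k,\qquad v_k\ge e^{-2}k^{-3/2}\ \text{ for }k\le\varepsilon^{-2},\tag{2}$$

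$$k^{3/2}v_k\to(2\pi)^{-1/2}\quad\text{when }k\to\infty\text{ and }k\varepsilon^2\to0.\tag{3}$$

Let $m(h)=\sum_kv_k(1-e^{-kh})$. The generating function equation of the branching process is $1-m=e^{-h-cm}$. Hence, for $h>0$,

$$h=\varepsilon m+\frac{m^2}2+\frac{m^3}3+\cdots,\qquad\frac1{mm'}=\frac\varepsilon m+\frac1{1-m}>1.\tag{4}$$

The following interpretation motivates the definitions. Suppose a fraction $M(h)$ of the total weight has been assigned by time $h$. An unassigned variable of weight $k$ then receives unit clauses at rate $k\gamma MM'$, where $\gamma=3\Delta/2$. If such variables are served at rate $k$, then $M=m$ and the load of the queue is $\gamma mm'$. By (4), the supremum of this load tends to $\gamma$ as $c\to1$. This is the barrier at $\Delta=2/3$. We now perturb the service rates.

Fix smooth functions $a,b_0:\mathbb R\to[0,1]$. Let $a$ be supported in $[1,2]$ and not identically zero. Let $b_0$ be supported in $[0,6]$ and equal to 1 on $[1,5]$. For parameters $R\ge3$, $g\in(0,1]$ and $\theta\in(0,1/2]$, set

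$$b(x)=b_0(x-R),\qquad K=\frac{\varepsilon^{-2}}{R+6},\qquad a_k(x)=a(x)\mathbf 1_{k\le K},\qquad\varphi_k(x)=\int_0^x(b-ga_k).$$

Then $|\varphi_k|\le6$, $|\varphi_k'|\le1$, and $\varphi_k=0$ on $[0,1]$. Define

$$r_k(h)=1+\theta b(kh)-\theta ga_k(kh)\in[\tfrac12,\tfrac32],\qquad s_k(h)=e^{-kh-\theta\varphi_k(kh)},$$

so that $s_k'=-kr_ks_k$. The number $s_k(h)$ will be the fraction of weight-$k$ variables still unassigned at time $h$. Finally, put

$$M_L(h)=\sum_{k\le L}v_k(1-s_k(h)),\qquad M=M_\infty,\qquad\Lambda(h)=\sum_kkv_k\,b(kh)\,s_k(h).$$

Since $r_k\le3/2$, equation (4) gives

$$M(h)\le m(3h/2)\le\sqrt{3h}.\tag{5}$$

**Lemma 5.** There are absolute constants $R,g,\theta$ as above and $\gamma\in(1,2]$ such that, for every $c\in[1/2,1)$:

(i) $M_L(h)\Lambda(h)\ge21g\sqrt R$ whenever $1/K\le h\le2$ and $L\ge\varepsilon^{-2}$;

(ii) $\gamma M(h)M'(h)\le1$ for all $h\ge0$.

*Proof.* **Choice of $g$ in terms of $R$.** Let $1/K\le h\le2$. Every $k\le(R+6)/h$ satisfies $k\le\varepsilon^{-2}$, so the lower bound in (2) applies to it. Also, an interval of length $4/h$ contains at least $2/h$ integers.

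Summing over $1\le kh\le5$ for $M_L$, and over $R+1\le kh\le R+5$ for $\Lambda$, gives

$$M_L(h)\ge\frac2h\,e^{-2}\Big(\frac h5\Big)^{3/2}(1-e^{-1/2}),\qquad\Lambda(h)\ge\frac2h\,e^{-2}\Big(\frac h{R+5}\Big)^{1/2}e^{-R-8}.$$

The powers of $h$ cancel in the product. So $M_L\Lambda\ge21c_0R^{-1/2}e^{-R}$ for a constant $c_0\in(0,1]$ independent of all the parameters. Setting $g=c_0e^{-R}/R$ proves (i).

**Choice of $R$.** Let $\varphi(x)=\int_0^x(b-ga)$ and $I=\int_0^\infty x^{-3/2}e^{-x}\varphi(x)\,dx$. Then

$$I\le6R^{-3/2}e^{-R}-c_0R^{-1}e^{-R}\int_0^\infty x^{-3/2}e^{-x}\Big(\int_0^xa\Big)dx.$$

The last integral is a positive constant. Fix $R$ so large that $I<0$.

**Choice of $\theta$.** Let $D(h)=\sum_kv_ke^{-kh}\varphi_k(kh)$, which does not depend on $\theta$. With an absolute implied constant,

$$r_k(h)s_k(h)=e^{-kh}\big[1+\theta(\varphi_k'-\varphi_k)(kh)+O(\theta^2)\big].$$

Multiply by $kv_k$ and sum over $k$. This gives $M'=m'+\theta D'+O(\theta^2)m'$, where $|D'|\le7m'$. Integrating gives $M=m+\theta D+O(\theta^2)m$, where $|D|\le7m$. Hence, for an absolute constant $C$ and all $h>0$,

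$$MM'\le mm'\,(1+\theta Q+C\theta^2),\qquad Q:=\frac Dm+\frac{D'}{m'},\qquad|Q|\le14.\tag{6}$$

We claim that $Q\to I/\sqrt\pi$ along every sequence of pairs $(c,h)$ on which $mm'\to1$.

By (4), such a sequence has $m\to0$ and $\varepsilon/m\to0$. It follows that

$$h\to0,\qquad m\sim\sqrt{2h},\qquad m'\sim(2h)^{-1/2},\qquad\varepsilon^2/h\to0,\qquad Kh\to\infty.$$

Writing $x_k=kh$, we have

$$h^{-1/2}D=\sum_kh\,(k^{3/2}v_k)\,x_k^{-3/2}e^{-x_k}\varphi_k(x_k),$$

$$h^{1/2}D'=\sum_kh\,(k^{3/2}v_k)\,x_k^{-1/2}e^{-x_k}(\varphi_k'-\varphi_k)(x_k).$$

The summands vanish for $x_k<1$ and are at most $7he^{-x_k}$ in absolute value. For $x_k$ in any fixed interval $[1,X]$, eventually $\varphi_k=\varphi$, and (3) holds uniformly. So the two sums converge to

$$\frac I{\sqrt{2\pi}}\qquad\text{and}\qquad\frac1{\sqrt{2\pi}}\int_0^\infty x^{-1/2}\big(e^{-x}\varphi(x)\big)'dx=\frac I{2\sqrt{2\pi}}.$$

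Thus $D/m$ and $D'/m'$ both tend to $I/(2\sqrt\pi)$, which proves the claim.

Since $I/\sqrt\pi<I/2<0$, the claim gives a $\zeta>0$ such that $mm'>1-\zeta$ implies $Q\le I/2$. This $\zeta$ is independent of $c$, $h$ and $\theta$. By (4) and (6), for small $\theta$ and all $c,h$,

$$MM'\le\max\big\{1+\theta I/2+C\theta^2,\ \ (1-\zeta)(1+14\theta+C\theta^2)\big\}.$$

Fix $\theta$ so small that the right side is less than 1. Then (ii) holds for some $\gamma\in(1,2]$. ∎

## 4. Running the queue: proof of Proposition 2

Take the constants of Lemma 5 and put $\Delta_0=2\gamma/3$. We need one elementary estimate.

**Lemma 6.** If $X,X'$ are independent $\mathrm{Po}(\mu)$ variables, then $\mathbb E\min(X,X')\le\mu\big(1-(1+6\mu)^{-1/2}\big)$.

*Proof.* The difference $Z=X-X'$ has $\mathbb EZ^2=2\mu$ and $\mathbb EZ^4=2\mu(1+6\mu)$. By Hölder's inequality,

$$\mathbb E|Z|\ge(\mathbb EZ^2)^{3/2}(\mathbb EZ^4)^{-1/2}=2\mu(1+6\mu)^{-1/2}.$$

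Now use $\min(X,X')=(X+X'-|Z|)/2$. ∎

Fix $c$, a $c$-admissible sequence, an integer $L\ge\varepsilon^{-2}$, a time horizon $H$, and a number of rounds $J$. Put $d=H/J$ and $h_j=jd$. Constants in $O(\cdot)$ may depend on $c,L,H$ but not on $d$ or $n$. We take $n$ large in terms of $d$, so errors $o(n)$ are absorbed in $O(d^2n)$.

Give the variables of weight greater than $L$ arbitrary values, and ignore the clauses that contain them. Let $U_0$ be the set of the other variables.

### The procedure

We assign disjoint batches $B_1,\dots,B_J\subseteq U_0$. Write $A_j=B_1\cup\dots\cup B_j$ and $U_j=U_0\setminus A_j$.

The batch sizes are fixed in advance: $U_j$ contains exactly $\lceil n_ks_k(h_j)\rceil$ variables of each weight $k\le L$. So $B_j$ has

$$nd\,v_kr_k(h_j)s_k(h_j)+O(d^2n)$$

places for weight $k$. A fraction $\theta b(kh_j)/r_k(h_j)$ of these, with the number rounded down, are *leader* places. The others are *ordinary*. By smoothness, the number of ordinary places for weight $k$ in $B_{j+1}$ is

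$$nd\,v_ks_k(h_j)\big(1-\theta ga_k(kh_j)\big)+O(d^2n).\tag{7}$$

Call $k$ a *target weight* in round $j$ if $k\le K$ and $1\le kh_j\le2$. Let $T_j$ be the set of variables in $U_j$ that have a target weight.

A *demand* of round $j$ is a clause with a false literal on $A_{j-1}$, a false literal on $B_j$, and its third literal on some $u\in U_j$. It is a unit clause waiting at $u$.

Round $j$ has three steps.

1. For each $k$, fill as many ordinary places of $B_j$ as possible with weight-$k$ variables that received a demand in round $j-1$. Give each a value satisfying one of its demands. Fill the remaining places with other variables of $U_{j-1}$ of that weight, in a fixed order. Set the additional ordinary variables to true, and leave the leaders unset.
2. Reveal all clauses with one literal on each of $A_{j-1}$, $B_j$ and $U_j$.
3. Give each leader the value that creates fewer demands on $T_j$, choosing true in a tie.

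At the end, assign the final batch $B_{J+1}:=U_J$ arbitrarily.

The multiplicities of the ordered triples of literals are independent Poisson variables. The set of triples inspected in round $j$ is determined by earlier revelations. No triple is inspected twice, because those inspected before round $j$ have two literals on $A_{j-1}$. Hence, conditional on the history, **all uninspected multiplicities keep their original independent Poisson laws**. This is the analogue of the uniformity lemma of [13].

### Arrivals in one round

Condition on the history through step 1 of round $j$. For $i\in B_j$, $\sigma\in\{0,1\}$ and $u\in U_j$, let $X_{i,\sigma,u}$ count the demands on $u$ that giving $i$ the value $\sigma$ would create. These counts are independent and Poisson, with means

$$6\Delta_0n\cdot\frac{w(A_{j-1})}{2n}\cdot\frac{w_i}{2n}\cdot\frac{w_u}n=\gamma\,\frac{w(A_{j-1})}n\cdot\frac{w_iw_u}n.\tag{8}$$

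Write $h=h_j$, and suppose that a target weight exists. Then $1/K\le h\le2$. All weights contributing to $\Lambda(h)$ are at most $(R+6)/h\le L$. So the leaders of $B_j$ have total weight $nd\,\theta\Lambda(h)+O(d^2n)$.

A leader $i$ compares two independent Poisson counts with common mean

$$\mu_i=\gamma\,\frac{w(A_{j-1})}n\,w_i\,\frac{w(T_j)}n\ \le\ 2\sqrt{3h}\cdot\frac{R+6}h\cdot3\sqrt h+o(1).$$

Here we used (5), (2) and $\sum_{k\ge1/h}k^{-3/2}\le3\sqrt h$. In particular $1+6\mu_i\le441R$.

Given the two counts, the demands they count fall on $T_j$ independently and in proportion to weight. By Lemma 6, the leader's choice therefore multiplies its expected number of demands on each target weight by at most $1-1/(21\sqrt R)$. The choice is independent of the counts outside $T_j$, so the expected demands there are unchanged.

Let $N_k$ be the number of demands of this round on variables of weight $k$. Let $\chi_k$ be the indicator that $k$ is a target weight. The prescribed batch sizes give

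$$w(A_{j-1})=nM_L(h)+O(dn),\qquad w(B_j)=nd\,M_L'(h)+O(d^2n).$$

Whether or not a target weight exists, summing (8) gives

$$\begin{aligned}\mathbb EN_k&\le nd\,v_ks_k(h)\Big[\gamma M_LM_L'-\chi_k\frac{\gamma\theta M_L\Lambda}{21\sqrt R}\Big]+O(d^2n)\\&\le nd\,v_ks_k(h)\,(1-\theta g\chi_k)+O(d^2n).\end{aligned}\tag{9}$$

The second line uses $M_LM_L'\le MM'$ and both parts of Lemma 5. Since $a_k(kh)\le\chi_k$, the expected arrivals (9) exceed the service capacity (7) by at most $O(d^2n)$.

The contributions to $N_k$ from different $i\in B_j$ are independent. Each is bounded by $\sum_{\sigma,u}X_{i,\sigma,u}$, a Poisson variable of mean $O(1)$. So $\operatorname{Var}N_k=O(n)$, and the expected excess of $N_k$ over (7) is $O(d^2n)$.

The number of demands on a given $u$ is at most $\sum_{i,\sigma}X_{i,\sigma,u}$, a Poisson variable of mean $O(d)$. So the expected number of pairs of demands on a common variable is also $O(d^2n)$.

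For $j<J$, the number of round-$j$ demands not satisfied in round $j+1$ is at most the number of such pairs plus the sum of the excesses. Its expectation is therefore $O(d^2n)$.

### Counting violated clauses

A violated clause is of one of three kinds.

- *It contains a variable of weight greater than $L$.* The expected number of such clauses is at most $3\Delta_0n\sum_{k>L}v_k+o(n)$.
- *It has two literals in the same batch.* Such triples are never inspected. Their expected number is at most $3\Delta_0n\sum_{j\le J+1}(w(B_j)/n)^2\le O(dn)+3\Delta_0ne^{-H}$, because $s_k(H)\le e^{-H/2}$.
- *Its literals lie in three different batches.* Then it is an unsatisfied demand of the middle batch's round. The rounds $j<J$ contribute $J\cdot O(d^2n)=O(dn)$ in expectation. Round $J$ has only $O(dn)$ expected demands in all.

Hence

$$\limsup_{n\to\infty}\frac{\mathbb E\operatorname{viol}(W(w,\Delta_0))}n\le3\Delta_0\Big(\sum_{k>L}v_k+e^{-H}\Big)+O(d).$$

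Let $d\to0$, and then $H,L\to\infty$. ∎

## 5. From few violations to none: proof of Lemma 3

For equal weights, this is the deletion argument of OpenAI [16], which builds on Carenini [6] and is presented by Panchenko [17]. We give a full proof of the weighted version.

Let clauses arrive in a rate-one Poisson process, and put $t_*=\Delta_0n$. An *$r$-assignment* gives each variable a value in $\{0,1,*\}$ and uses at most $r$ stars. A star satisfies both literals of its variable.

Let $\tau_r$ be the first time that no $r$-assignment satisfies the arrived clauses, capped at $t_*$. Define $\tau_r^v\ge\tau_r$ in the same way after deleting the variable $v$ and all clauses containing it.

**Claim.** $\mathbb E(\tau_r^v-\tau_r)^{5/4}\le Cw_v^2$ for an absolute constant $C$.

*Proof.* Let $S_t$ be the set of $r$-assignments of $V\setminus\{v\}$ that satisfy all $v$-free clauses arriving by time $t$. These sets decrease with $t$.

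Take the clauses arriving by time $t_*$ that contain the literal $\bar v$ but not the literal $v$, and erase $\bar v$ from them. Call this collection $\Pi^1$, and define $\Pi^0$ symmetrically. The two collections are identically distributed, independent of each other, and independent of $(S_t)$.

Say that a collection of clauses *kills* a set $S$ if no member of $S$ satisfies them all. Put $x(S)=\mathbb P(\Pi^1\text{ kills }S)$. If $\tau_r<t_*$, then both $\Pi^0$ and $\Pi^1$ kill $S_{\tau_r}$, since otherwise we could extend a member of it to $v$. Applying this to the smallest of the sets $S_t$ with $x(S_t)\le\xi$ gives

$$\mathbb P\big(\tau_r<t_*,\ x(S_{\tau_r})\le\xi\ \big|\ (S_t)_t\big)\le\xi^2\qquad(\xi\ge0).\tag{10}$$

For $\xi\in(0,1]$, let $\rho_\xi=\inf\{t:x(S_t)\ge\xi\}$. We show that

$$\mathbb E(\tau_r^v-\rho_\xi)_+^{5/4}\le C'(w_v/\xi)^{15/8}.\tag{11}$$

Put

$$y=\frac{w_v}{2n},\qquad z=\Big(\frac{\xi}{24w_v}\Big)^{1/2},\qquad\ell=\frac{12w_v}z.$$

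Then $\ell/\xi$ is a constant multiple of $(w_v/\xi)^{3/2}$. If $z<y$, then $\ell>24n>t_*$ and (11) is immediate. So assume $z\ge y$.

For a nonempty set $S'$, let $q$ be the probability that a $w$-random literal avoids $v$ and is false throughout $S'$. The clauses of $\Pi^1$ that kill $S'$ by themselves have total intensity

$$t_*\big((q+y)^3-q^3\big)\le3w_v(q+y)^2\le12w_v\Big(\frac{q^3}z+z^2\Big)=\ell q^3+\frac\xi2.$$

For the $v$-free clauses in a time block of length $\ell$, the corresponding intensity is $\ell q^3$.

Interpolate between these two Poisson processes using (1), with $\Phi$ the indicator of killing $S$ and with $S'$ the set of survivors. It follows that such a block kills $S$ with probability at least $x(S)-\xi/2$.

After the stopping time $\rho_\xi$, each successive block therefore empties $S_t$ with conditional probability at least $\xi/2$. So $(\tau_r^v-\rho_\xi)_+$ is dominated by $\ell$ times a geometric variable of mean $2/\xi$. This proves (11).

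Now split the event $\tau_r<t_*$ according to $2^{-j-1}<x(S_{\tau_r})\le2^{-j}$, for $j\ge0$. The value $x(S_{\tau_r})=0$ has probability zero by (10). On the $j$th part, $\tau_r\ge\rho_{2^{-j-1}}$. Both $\tau_r^v$ and $\rho_\xi$ are determined by $(S_t)$, so (10) and (11) give

$$\mathbb E(\tau_r^v-\tau_r)^{5/4}\le\sum_{j\ge0}4^{-j}\,C'\,(2^{j+1}w_v)^{15/8}\le Cw_v^2.$$

This proves the Claim. ∎

Suppose $\tau_{r+1}>\tau_r$, and take an $(r+1)$-assignment satisfying all clauses that arrive before $\tau_{r+1}$. It has exactly $r+1$ stars, and each starred variable $v$ has $\tau_r^v\ge\tau_{r+1}$. Hence

$$(r+1)(\tau_{r+1}-\tau_r)^{5/4}\le\sum_v(\tau_r^v-\tau_r)^{5/4}.$$

By the Claim and Jensen's inequality, $\mathbb E(\tau_{r+1}-\tau_r)=O\big((n/(r+1))^{4/5}\big)$. Summing gives

$$\mathbb E(\tau_r-\tau_0)=O(n^{4/5}r^{1/5}).$$

By hypothesis there is $r=o(n)$ such that whp some assignment violates at most $r$ clauses at time $t_*$. Starring one variable in each violated clause shows that $\tau_r=t_*$ whp. Therefore $\mathbb E(t_*-\tau_0)=o(n)$. Markov's inequality gives $\mathbb P(\tau_0\le\Delta n)\to0$, which proves Lemma 3. ∎

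The proof of Theorem 1(a) is now complete.

## 6. The upper bound

Let $f(q)=cq^2+\Delta q^3$. Let $N:[0,\infty)\to[0,\infty)$ be bounded, nonincreasing, right-continuous, and zero on $[1,\infty)$. Define a finite measure $\mu$ on $(0,1]$ by

$$\mu(x,\infty)=\tfrac12f'(N(x))=cN(x)+\tfrac32\Delta N(x)^2.$$

Let $Y$ be the sum of the points of a Poisson process of intensity $\mu$. The next lemma is the replica-symmetric interpolation bound [3, 10, 18] in the form we need.

**Lemma 7.** For every $n$,

$$\frac{\mathbb E\operatorname{viol}(P_n(c,\Delta))}n\ \ge\ \mathcal B_c(N):=\int_0^1\Big[\mathbb P(Y>x)^2-cN(x)^2-2\Delta N(x)^3\Big]dx.$$

*Proof.* For $t\in[0,1]$, take the clauses of $P_n(tc,t\Delta)$, each costing 1 if violated. Also attach to each of the $2n$ literals an independent Poisson process of penalties with intensity $(1-t)\mu$. These penalties are paid if the literal is false. Let $e(t)$ be the expected minimum total cost, divided by $n$.

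Then $e(1)$ is the left side of the lemma. At $t=0$ the variables decouple, and each pays the minimum of two independent copies of $Y$. So $e(0)\ge\int_0^1\mathbb P(Y>x)^2dx$.

Let $X(\ell)\ge0$ be the increase in the minimum cost when the literal $\ell$ is required to be true. Let $q(x)$ be the fraction of literals with $X(\ell)>x$.

Adding a clause $\ell_1\vee\dots\vee\ell_k$ raises the minimum by $\min\{1,X(\ell_1),\dots,X(\ell_k)\}$. The average of this over the literals is $\int_0^1q(x)^kdx$. Adding a penalty $y$ at $\ell$ raises the minimum by $\min\{y,X(\ell)\}$. By (1) and the convexity of $f$ on $[0,\infty)$,

$$e'(t)=\mathbb E\int_0^1\big[f(q)-f'(N)q\big]dx\ge\int_0^1\big[f(N)-f'(N)N\big]dx=-\int_0^1\big[cN^2+2\Delta N^3\big]dx.$$

Integrate over $t$. ∎

**Proof of Theorem 1(b).** For $\alpha\in(0,1)$ let

$$\psi(x)=\max(x,\alpha)^{-1/3}\,\mathbf 1_{x<1}.$$

Then $\psi(x)=\nu(x,\infty)$, where $\nu$ has density $\frac13y^{-4/3}$ on $(\alpha,1)$ and a unit atom at 1. Put

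$$G(x)=(\nu\otimes\nu)\{(y,y'):\ y\le x,\ y'\le x,\ y+y'>x\}.$$

Take $c=1$ and $N=s\psi$, and let $s\to0$ with $\alpha$ fixed. Then $\mu=s\nu+O(s^2)$ in total variation. Writing $|\cdot|$ for total mass, we have

$$(\nu\otimes\nu)\{y+y'>x\}=2|\nu|\psi(x)-\psi(x)^2+G(x).$$

Expand according to the number of Poisson points. Uniformly in $x$,

$$\begin{aligned}\mathbb P(Y>x)&=e^{-|\mu|}\Big[\mu(x,\infty)+\tfrac12(\mu\otimes\mu)\{y+y'>x\}\Big]+O(s^3)\\&=s\psi+\tfrac12s^2\big[(3\Delta-1)\psi^2+G\big]+O(s^3).\end{aligned}$$

The terms of order $s^2$ in $\mathcal B_1$ cancel, leaving

$$\mathcal B_1(s\psi)=s^3\int_0^1\big[(\Delta-1)\psi^3+\psi G\big]dx+O(s^4).\tag{12}$$

We evaluate this integral as $\alpha\to0$. First, $\int_0^1\psi^3=1+\ln(1/\alpha)$. Next, $G(x)=0$ for $x\le\alpha$. For $\alpha<x<1$, scaling gives $G(x)=x^{-2/3}\kappa(\alpha/x)$, where

$$\kappa(u)=\frac19\iint_{u<y,y'\le1<y+y'}(yy')^{-4/3}\,dy\,dy'.$$

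As $u\downarrow0$, $\kappa(u)$ increases to

$$\kappa(0)=\frac13\int_0^1y^{-4/3}\big((1-y)^{-1/3}-1\big)dy.$$

The beta function identity

$$\int_0^1y^{z-1}\big((1-y)^{-1/3}-1\big)dy=\frac{\Gamma(z)\Gamma(2/3)}{\Gamma(z+2/3)}-\frac1z$$

holds for $\operatorname{Re}z>0$ and extends analytically to $\operatorname{Re}z>-1$. Take $z=-1/3$ and use $\Gamma(-1/3)=-3\Gamma(2/3)$. This gives $\kappa(0)=1-\Delta^*$. Therefore

$$\int_0^1\psi G\,dx=\int_\alpha^1\kappa(u)\frac{du}u=(1-\Delta^*+o(1))\ln\frac1\alpha.$$

So the integral in (12) equals $(\Delta-\Delta^*+o(1))\ln(1/\alpha)$.

Given $\Delta>\Delta^*$, fix $\alpha$ so that this is positive. Then fix $s$ so that $\mathcal B_1(s\psi)>0$. The quantity $\mathcal B_c(s\psi)$ is continuous in $c$, so it is positive for some $c<1$. By Lemma 7, $\mathbb E\operatorname{viol}(P_n(c,\Delta))\ge3\eta n$ for some $\eta>0$.

We can couple $P_n(c,\Delta)$ and $F_n(c,\Delta)$ so that they differ in $O(\sqrt n)$ clauses in expectation. Changing one clause changes $\operatorname{viol}$ by at most 1. Hence $\mathbb E\operatorname{viol}(F_n(c,\Delta))\ge2\eta n$ for large $n$. The bounded differences inequality gives $\operatorname{viol}(F_n(c,\Delta))\ge\eta n$ with probability $1-e^{-\Omega(n)}$. ∎

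## 7. A consequence for backtracking search

ORDERED-DLL satisfies a unit clause whenever one exists. Otherwise it branches on the first unassigned variable, trying false first. It backtracks on a contradiction.

**Corollary 8.** Let

$$r>\Delta^*+\frac43+\frac4{9\Delta^*}=2.6671\ldots$$

On a random 3-SAT formula with $rn$ clauses, ORDERED-DLL takes time $2^{\Omega(n)}$ with probability bounded away from zero.

*Proof.* We follow the reduction of Achlioptas, Beame and Molloy [1], which rests on two facts.

1. ([7, 1]) Put $c(t)=\frac32rt(1-t)$ and $\Delta(t)=r(1-t)^2$, and suppose that $c(\cdot)<1$ on $[0,t]$. With probability bounded away from zero, the first descent reaches a residual formula on $(1-t+o(1))n$ variables with no empty or unit clauses. Its 2- and 3-clause densities are $c(t)+o(1)$ and $\Delta(t)+o(1)$, and it is uniformly random given its clause counts.
2. ([1]) For fixed $c<1$ and $\Delta$, whp every resolution refutation of $F_n(c,\Delta)$ has size $2^{\Omega(n)}$.

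Since $r>8/3$, the equation $c(t)=1$ has a first root $t_0<1/2$. The number $\Delta_1=\Delta(t_0)$ satisfies $\Delta_1>2/3$ and

$$r=\Delta_1+\frac43+\frac4{9\Delta_1}.$$

The right side is increasing for $\Delta_1>2/3$, so $\Delta_1>\Delta^*$.

By Theorem 1(b) and monotonicity, the residual formula at a time slightly before $t_0$ is whp unsatisfiable. The algorithm must refute it before backtracking past that point. Its search tree yields a resolution refutation, which has exponential size by fact 2. ∎

## References

[1] D. Achlioptas, P. Beame, M. Molloy. A sharp threshold in proof complexity yields lower bounds for satisfiability search. *J. Comput. Syst. Sci.* 68 (2004).

[2] D. Achlioptas, L. Kirousis, E. Kranakis, D. Krizanc. Rigorous results for random (2+p)-SAT. *Theoret. Comput. Sci.* 265 (2001).

[3] D. Achlioptas, R. Menchaca-Mendez. Unsatisfiability bounds for random CSPs from an energetic interpolation method. *ICALP* 2012.

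[4] D. Achlioptas, R. Menchaca-Mendez. Exponential lower bounds for DPLL algorithms on satisfiable random 3-CNF formulas. *SAT* 2012.

[5] G. Biroli, R. Monasson, M. Weigt. A variational description of the ground state structure in random satisfiability problems. *Eur. Phys. J. B* 14 (2000). arXiv:cond-mat/9907343.

[6] G. Carenini. A polynomial scaling window for random k-SAT and a proof of the satisfiability conjecture. ECCC TR26-229 (2026).

[7] M.-T. Chao, J. Franco. Probabilistic analysis of two heuristics for the 3-satisfiability problem. *SIAM J. Comput.* 15 (1986).

[8] V. Chvátal, B. Reed. Mick gets some (the odds are on his side). *FOCS* 1992.

[9] P. Erdős, A. Rényi. On the evolution of random graphs. *Publ. Math. Inst. Hungar. Acad. Sci.* 5 (1960).

[10] S. Franz, M. Leone. Replica bounds for optimization problems and diluted spin systems. *J. Stat. Phys.* 111 (2003).

[11] A. Frieze, S. Suen. Analysis of two simple heuristics on a random instance of k-SAT. *J. Algorithms* 20 (1996).

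[12] A. Goerdt. A threshold for unsatisfiability. *J. Comput. Syst. Sci.* 53 (1996).

[13] G. Istrate. On the satisfiability of random k-Horn formulae. arXiv:cs/0007029 (2000).

[14] R. Monasson, R. Zecchina. Tricritical points in random combinatorics: the (2+p)-SAT case. *J. Phys. A* 31 (1998). arXiv:cond-mat/9810008.

[15] R. Monasson, R. Zecchina, S. Kirkpatrick, B. Selman, L. Troyansky. Determining computational complexity from characteristic 'phase transitions'. *Nature* 400 (1999).

[16] OpenAI. Computing the random 3-SAT threshold. Preprint, github.com/openai/math (2026).

[17] D. Panchenko. The satisfiability threshold for random K-SAT and the zero-temperature Mézard–Parisi formula. arXiv:2611.35973 (2026).

[18] D. Panchenko, M. Talagrand. Bounds for diluted mean-fields spin glass models. *Probab. Theory Related Fields* 130 (2004).
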